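\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\num}{\par\vspace{3mm}\noindent\refstepcounter{subsection}\textbf{\thesubsection.} }
\newcommand{\tpoint}[1]{\num\emph{#1. ---} }
\newcommand{\epoint}[1]{\num\emph{#1.} }
\newcommand{\bpoint}[1]{\num\textbf{#1.} }

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
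\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\pagestyle{plain}
\title{The moduli space of $n$ points in projective space is cut out by
binomials of degree at most three when $n$ is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howard, Millson, Snowden and Vakil showed that the moduli space of weighted
points on the projective line is, with one exception, cut out by linear
equations and binomial quadrics. We find the corresponding equations in every
dimension. In characteristic $0$, once the total weight is at least $2r^7$, the
quotient $(\proj^{r-1})^n/\!/SL_r$ is embedded by its invariants of lowest
degree, and is cut out scheme-theoretically by linear equations and evident
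binomials of degrees two and three. Once the total weight is at least $16r^8$,
these invariants generate the ring. For large total weight the equations are
valid over $\Z[1/r!]$. The form of the answer is forced: for equal weights the
cubics are needed when $r\geq 3$, the binomials fail to generate the ideal when
$r\geq 4$, and the threshold is at least quadratic in $r$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our subject is the space of $n$ ordered points in $\proj^{r-1}$, $r \geq 2$,
modulo projective equivalence. Positive integer weights $\vw=(w_1,\dots,w_n)$
determine a graded ring of invariants $R_{\vw}$ and a Geometric Invariant Theory
quotient
$$M_{\vw}=\Proj R_{\vw}=(\proj^{r-1})^n/\!/SL_r .$$
The degree of an invariant is divisible by $r$. So, replacing $\vw$ by its least
suitable multiple, we assume throughout that the total weight is
$$|\vw|=rm$$
for an integer $m$. The case $\vw=1^n$ is called \emph{equilateral}. The
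invariants of lowest degree are spanned by the products $X_\Ga$ of $m$
determinants in which the $i$th point occurs $w_i$ times. We would like to know
whether they embed $M_{\vw}$, and which equations define the image.

For $r=2$ the $X_\Ga$ generate $R_{\vw}$ by Kempe's theorem \cite{kempe}. The
main theorem of Howard, Millson, Snowden and Vakil \cite{hmsv1} says, in
characteristic $0$, that $M_{\vw}$ is then cut out by the linear \emph{sign} and
\emph{Pl\"ucker relations} and by the quadratic \emph{simple binomial
relations}, unless $\vw=1^6$. For $r\geq 3$ even the first statement fails: the
space of six points in the plane maps two-to-one onto $\proj^4$ \cite{do}. We
show that such failures are confined to weights of size polynomial in $r$.

A \emph{binomial relation} of degree $d$ is an identity
$X_{\Ga_1}\cdots X_{\Ga_d}=X_{\Ga'_1}\cdots X_{\Ga'_d}$ that holds because the
two sides consist of the same determinants, differently grouped. It has
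\emph{size} at most $L$ if each $X_{\Ga'_i}$ differs from $X_{\Ga_i}$ in at most
$L$ determinants. The simple binomial relations of \cite{hmsv1} have degree $2$
and size $2$.

\tpoint{Main Theorem}\label{main}
{\em Let $r\geq 2$ and $|\vw|=rm$.
\begin{enumerate}
\item[(a)] Over a field of characteristic $0$, if $m\geq 2r^6$ then the $X_\Ga$
embed $M_{\vw}$ in projective space. The image is cut out scheme-theoretically
by the sign and Pl\"ucker relations together with the binomial relations of
degrees $2$ and $3$ and size at most $2r^6$.
\item[(b)] Over a field of characteristic $0$, if $m\geq 16r^7$ then the $X_\Ga$
generate the ring $R_{\vw}$.
\item[(c)] There is a constant $m_0(r)$ such that \textup{(a)} holds over
$\Z[1/r!]$ with $m_0(r)$ in place of $2r^6$.
\end{enumerate}}

In particular, the degrees and sizes of the equations do not depend on $n$ or
$\vw$. The strictly semistable locus is included, in (c) as well as in (a).

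The case of the line suggests that one should try to remove the cubics, or to
pass from the scheme to its ideal, as asked for $r=2$ in \cite{hmsv1}. Neither
is possible in general. Nor can the hypotheses on $m$ and on the characteristic
be dropped.

\tpoint{Theorem (limits of the Main Theorem)}\label{limits}
{\em Let $\vw=1^n$ with $n=rm$, and work over an algebraically closed field.
\begin{enumerate}
\item[(a)] If $r\geq 3$ and $m\geq 3$, the image of $M_{\vw}$ is not an
intersection of quadrics, even as a set.
\item[(b)] If $r\geq 4$, $m\geq 2r+4$ and the characteristic is $0$, the sign,
Pl\"ucker and binomial relations, of all degrees and sizes, do not generate the
ideal of relations.
\item[(c)] If $2\leq m<r/2$, the $X_\Ga$ do not embed $M_{\vw}$.
\item[(d)] If $r=3$, $m\geq 3$ and the characteristic is $2$, the sign,
Pl\"ucker and binomial relations have a common zero outside the image of
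$M_{\vw}$.
\end{enumerate}}

Here is an outline. Section~\ref{graphical} describes the relations and proves
Theorem~\ref{limits}. Section~\ref{kempesec} proves part (b) of the Main
Theorem. A computation with Casimir operators reduces generation in all degrees
to a statement about covariants in degree two. These are covariants of symmetric
matrices, for which polynomial bounds are within reach.

The last two sections prove (a) and (c), and are independent of
Section~\ref{kempesec}. In Section~\ref{chart} we use some of the points to make
coordinate frames for a bounded number of the others. In these coordinates the
binomial relations become the equations of the toric variety of the Birkhoff
polytope, which is the source of the cubics. It follows that a solution of our
equations restricts to a genuine configuration on small sets of points. In
Section~\ref{proofsec} we glue these configurations and show that the result
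recovers the solution.

\bpoint{Earlier work and related questions}
For $r=2$ more is known than we prove here. Following \cite{hmsv1,hmsv2}, it was
shown in \cite{hmsv3} that for $\vw \neq 1^6$ simple binomials generate the
ideal over $\Q$, and that quadrics generate it over $\Z[1/12!]$. Hering and
Howard \cite{hh} found quadratic Gr\"obner bases for even weights. For general
$r$, Howard \cite{howard} proved that the $X_\Ga$ have no common zero on
$M_{\vw}$. Howard and McAllister \cite{hm} deduced that $R_{\vw}$ is generated
in degrees less than its Krull dimension. They also showed that the
Gelfand--Tsetlin degeneration, which is useful for $r=2$, needs generators of
degree exponential in $n$ when $r=3$. The failure of projective normality for
$2r$ points is treated in \cite{ns}.

Two of our methods come from \cite{hmsv1}: the passage to bipartite graphs, and
the reconstruction of a point from overlapping subsets. The main outside inputs
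are the bounds of Derksen and Makam for matrix semi-invariants \cite{dm}, the
Brian\c{c}on--Skoda theorem, and the theorem of Yamaguchi, Ogawa and Takemura on
the Birkhoff polytope \cite{yot}.

Our thresholds are polynomial but presumably not optimal, and the constant
$m_0(r)$ given by the proof is much larger. We leave the following open.

\medskip\noindent
\textbf{Question.} Does the Main Theorem hold for $m\geq cr$, with $c$ an
absolute constant? By Theorem~\ref{limits}(c), this would be the best possible
order.

\medskip\noindent
\textbf{Question.} In characteristic $0$, is the bound $m\geq 16r^7$ enough for
the ideal of relations to be generated in degree at most three? By
Theorem~\ref{limits}(b), quadrics other than binomials would be needed.

\section{The invariants of $n$ points in $\proj^{r-1}$ as a graphical algebra}
\label{graphical}

An \emph{edge} is an ordered $r$-tuple of vertices from $\{1,\dots,n\}$, and a
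\emph{graph} is a multiset of edges. Unions of graphs are written as products.
The \emph{multidegree} of a graph records how often each vertex occurs. A
\emph{matching} of a set $Q$ is a graph containing each vertex of $Q$ once and
no other vertex. If $Q$ is not mentioned, it is the set of all vertices.

Let $x_1,\dots,x_n$ be vectors of $r$ indeterminates. For an edge
$e=(p_1,\dots,p_r)$ put $[e]=\det(x_{p_1},\dots,x_{p_r})$, and put
$X_\Ga=\prod_{e\in\Ga}[e]$. By the First Fundamental Theorem, which holds over
any ring \cite{dp}, the graded piece $R_{\vw,d}$ is spanned by the $X_\Ga$ of
multidegree $d\vw$. In the equilateral case we write $R=\bigoplus R_d$ for
$R_{\vw}$, and $R(Q)=\bigoplus R_d(Q)$ for the same ring made from a subset $Q$
of the vertices.

For general $\vw$, replace vertex $i$ by a \emph{clump} of $w_i$ vertices.
Identifying the vectors in each clump gives a map
\begin{equation}\label{clump}
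R_{1^{|\vw|}}\longrightarrow R_{\vw}.
\end{equation}
It is surjective, since the $dw_i$ occurrences of $i$ in a graph can be shared
equally among the vertices of its clump.

\epoint{The sign and Pl\"ucker (linear) relations}\label{linear}
The sign relations say that $X_\Ga$ is alternating in the entries of each edge.
In particular it vanishes if an edge has a repeated vertex. The Pl\"ucker
relations are
$$X_{e\cdot f\cdot\Ga}=\sum X_{e'\cdot f'\cdot\Ga},$$
where $1\leq j\leq r$ is fixed, and the sum is over the $\binom rj$ ways to
exchange the first $j$ entries of the edge $f$ with $j$ entries of the edge $e$,
keeping their order. These relations span all linear relations among the
$X_\Ga$ over $\Z$ \cite[\S 8.1]{fulton}.

\epoint{The binomial relations}\label{binomial}
If $\Ga_i$ and $\Ga'_i$ have multidegree $\vw$ and
$\Ga_1\cdots\Ga_d=\Ga'_1\cdots\Ga'_d$, then
$\prod X_{\Ga_i}=\prod X_{\Ga'_i}$. The size of this relation is the largest of
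the numbers of edges in which $\Ga'_i$ differs from $\Ga_i$. For example, in the
equilateral case, if $\Ga,\Ga'$ are matchings of a set of $kr$ vertices and
$\Theta,\Theta'$ are matchings of its complement, then
\begin{equation}\label{quad}
X_{\Ga\cdot\Theta}\,X_{\Ga'\cdot\Theta'}=X_{\Ga'\cdot\Theta}\,X_{\Ga\cdot\Theta'}
\end{equation}
has size at most $k$. For a cubic example, take $(r-1)$-tuples $A_1,A_2,A_3$,
vertices $p_1,p_2,p_3$, and a matching $\Theta$ of the remaining vertices. For a
permutation $\sigma$ of $\{1,2,3\}$ put
$\Ga_\sigma=\Theta\cdot\prod_i(A_i,p_{\sigma(i)})$. Then
\begin{equation}\label{segre}
\prod_{\sigma\text{ even}}X_{\Ga_\sigma}=\prod_{\sigma\text{ odd}}X_{\Ga_\sigma}.
\end{equation}
For six points on the line this is the Segre cubic.

\epoint{Semistability}\label{edmonds}
By Edmonds' theorem \cite{edmonds}, a list of $rm$ vectors in $r$-space can be
partitioned into bases if and only if every subspace $U$ contains at most
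$m\dim U$ of them. If some $X_\Ga$ of multidegree $d\vw$, $d>0$, is nonzero at a
configuration, then the list in which $x_i$ is repeated $w_i$ times satisfies
this condition. Hence the $X_\Ga$ of multidegree $\vw$ have no common zero on
$M_{\vw}$, as in \cite{howard}.

The rest of this section proves Theorem~\ref{limits}. We write
$\ve_1,\dots,\ve_r$ for the standard basis and $E_{ab}$ for the matrix units.

\epoint{Quadrics do not suffice}
Let $r,m\geq 3$. Let three points $p_1,p_2,p_3$ move in the span of
$\ve_1,\ve_2,\ve_3$, and let $y_{ij}$ be the $i$th coordinate of $p_j$. Of the
other points, put $m-1$ at each of $\ve_1,\ve_2,\ve_3$ and $m$ at each remaining
$\ve_i$. By torus invariance, every $X_\Ga$ restricts to a combination of the six
monomials $y_\sigma=\prod_i y_{i\sigma(i)}$. Choose disjoint tuples $A_i$ having
one point at each $\ve_j$ with $j\neq i$, and let $\Theta$ divide the remaining
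points into bases. Then $X_{\Ga_\sigma}$ restricts to $\pm y_\sigma$, with sign
independent of $\sigma$.

So the image of this family is dense in the irreducible cubic hypersurface
$\prod_{\text{even}}y_\sigma=\prod_{\text{odd}}y_\sigma$ of a linear subspace
$\proj^5$. Every quadric containing the image of $M_{\vw}$ contains this
$\proj^5$, but \eqref{segre} does not vanish on it. This proves
Theorem~\ref{limits}(a).

\epoint{Binomials do not generate the ideal}\label{notideal}
Substituting $Z_p=x_py_p^T$ identifies $R_1\otimes R_1$ with the multilinear
functions of $n$ matrices $Z_p$ that are invariant under left and right
multiplication by $SL_r$. A function that vanishes on symmetric matrices gives a
quadratic relation.

Let $r\geq 4$ and $g=(-I_4)\oplus I_{r-4}\in SL_r$. Let $\Lambda$ be evaluation
at a tuple with $Z_p^T=gZ_p$ for all $p$. The value
$\Lambda(X_\Ga\otimes X_{\Ga'})$ is a product over the connected components of
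$\Ga\cdot\Ga'$. Exchanging $\Ga$ and $\Ga'$ on one component amounts to
transposing the matrices there, and so does not change the value. The two sides
of a quadratic binomial relation differ by such exchanges. Thus $\Lambda$ is a
functional on $\Sym^2R_1$ that kills all quadratic binomial relations. It
suffices to find a quadratic relation that some such $\Lambda$ does not kill.

Given five matrices $Z_0,\dots,Z_4$, put $Y_i=Z_0^{-1}Z_i$, and form the
commutators $K=[Y_1,Y_2]$ and $K'=[Y_3,Y_4]$. Let $j=\lfloor r/2\rfloor+1$, and
let $c$ be the coefficient of $t^j$ in the power series $\det(1+tKK')^{1/2}$.
Since $m\geq 2r+4\geq 4j$, the function $\Phi=\det(Z_0)^m c$ is an invariant
polynomial of degree $n$. If the $Z_i$ are symmetric, then $K$ and $K'$ are
skew-symmetric in a basis orthonormal for $Z_0$. Then $\det(1+tKK')$ is the
square of the Pfaffian of
$\left(\begin{smallmatrix}tK&I\\-I&K'\end{smallmatrix}\right)$, so $\Phi=0$.

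On the other hand, in $2\times2$ blocks on the first four coordinates, take
$$Z_0=\begin{pmatrix}0&I\\-I&0\end{pmatrix}\oplus I_{r-4},\quad
Y_1=\begin{pmatrix}E_{12}&0\\0&E_{21}\end{pmatrix}\oplus 0,\quad
Y_2=\begin{pmatrix}0&E_{12}-E_{21}\\0&0\end{pmatrix}\oplus 0,$$
and $Y_3=Y_2^T$, $Y_4=Y_1^T$. Then $Z_i^T=gZ_i$ for all $i$, $K=-2E_{13}$ and
$K'=K^T$. So $\det(1+tKK')=1+4t$ and $\Phi\neq0$. The full polarization of
$\Phi$ is the required relation. This proves Theorem~\ref{limits}(b).

\epoint{A lower bound for the threshold}
Let $m\geq 2$ and $r\geq 2m+1$. Put $m-1$ points at each $\ve_j$, and let the
other $r$ points be $y_i=\sum_j y_{ij}\ve_j$, with $y_{ii}=1$. Number the edges
of a matching $\Ga$ from $1$ to $m$. If $X_\Ga$ does not vanish on this family,
there is for each $j$ exactly one edge $b_j$ containing none of the points fixed
at $\ve_j$. Let $a_i$ be the edge containing $y_i$. Writing $X_\Ga$ as a block
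diagonal determinant and expanding along the fixed points gives
$$X_\Ga=\pm\det(\delta_{a_ib_j}\,y_{ij})_{1\leq i,j\leq r}.$$
Consider the monomials $y_{i_0i_1}y_{i_1i_2}\cdots y_{i_{2m}i_0}$, where $i_0=1$
and $\tau=(i_1,\dots,i_{2m})$ is an ordering of $2,\dots,2m+1$. Up to a factor
independent of $\tau$, the coefficient of such a monomial in $X_\Ga$ is
$\tr(T_{i_0}\cdots T_{i_{2m}})$, where $T_i$ is the $m\times m$ matrix
$E_{b_ia_i}$.

Let $\partial$ send this monomial to $\sgn\tau$, and all other torus-invariant
monomials to $0$. These monomials are indecomposable among torus invariants, so
$\partial$ is a derivation at the point $y_i=\ve_i$, and gives a tangent vector
to $M_{\vw}$. By the Amitsur--Levitzki identity
$\sum_\tau\sgn(\tau)T_{i_1}\cdots T_{i_{2m}}=0$ \cite{al}, it kills every
$X_\Ga$. But it is not zero. Indeed, let $B_0$ be an edge consisting of one point
at each $\ve_j$, and let $B=(y_1,\dots,y_r)$. For each permutation $\sigma$,
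$$\prod_i\,[B_0\text{ with its $\sigma(i)$th entry replaced by }y_i]
\;\Big/\;[B_0]^{r-1}[B]$$
is a regular function on $M_{\vw}$ near our point, and it restricts to
$\prod_i y_{i\sigma(i)}/\det(y_{ij})$. This proves Theorem~\ref{limits}(c).

\epoint{An extra point in characteristic $2$}
Let $r=3$ and $m \geq 3$. Since $\binom 31$, $\binom 32$ and $\binom 33$ are odd,
setting every $X_\Ga$ equal to $1$ satisfies all our relations. Suppose this
point came from a configuration. Then no three points would be collinear. Also
$[123][456]=[124][356]$, which says that the lines $12$, $34$, $56$ are
concurrent. The same would hold for $12$, $34$, $57$, so the point $5$ would lie
on the line $12$. This contradiction proves Theorem~\ref{limits}(d).

\section{Kempe's theorem in every dimension}\label{kempesec}

In this section we prove Theorem~\ref{main}(b). By \eqref{clump} we may take
$\vw=1^n$. The statement is defined over $\Q$, so we may work over $\C$. Let
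$V=\C^r$ and $G=SL(V)$. Let $A_d$ be the space of polynomials of degree $d$ in
each of $x_1,\dots,x_n$, so that $R_d=A_d^G$.

The center of $G$ acts trivially on $A_d$, so its highest weights can be written
as $\la\in\Z^r$ with $\sum\la_a=0$. The \emph{level} of the irreducible
representation $V_\la$ is $\ell(\la)=\frac12\sum|\la_a|$. Thus $V_\la$ occurs in
$\End(V)^{\otimes k}$ if and only if $\ell(\la)\leq k$. Let $A_d^{\leq k}$ be
the sum of the isotypic components of $A_d$ of level at most $k$.

\tpoint{Proposition}\label{pair}
{\em Let $k\geq 0$, $k_1=\lceil k/2\rceil$ and $k_2=\lfloor k/2\rfloor$. If
$m\geq(r^2+1)k+2r^7$, then $A_2^{\leq k}$ is contained in the span of
$A_1^{\leq k_1}\cdot A_1^{\leq k_2}$.}

\begin{proof}
Let $Y=(\Sym^2V)^N$ be the space of $N$-tuples $Z=(Z_i)$ of symmetric matrices.
Let $\cM_j$ be the space of $G$-equivariant polynomial maps
$Y\to\End(V)^{\otimes k}$ that are homogeneous of degree $rj$. Define
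$\cN_j\subset\cM_j$ as follows. Take two copies $V_1,V_2$ of $V$ and a
$(G\times G)$-equivariant polynomial map
$$(V_1\otimes V_2)^N\to\End(V_1)^{\otimes k_1}\otimes\End(V_2)^{\otimes k_2}$$
of degree $rj$. Restrict it to $Y$, and then permute the $k$ factors $V$ and the
$k$ factors $V^*$ of the target. The maps so obtained span $\cN_j$.

It suffices to show that $\cM_m=\cN_m$. Indeed, take $N=n$ and
$Z_p=x_px_p^T$. The components of the multilinear elements of $\cM_m$ span
$A_2^{\leq k}$, and those of the multilinear elements of $\cN_m$ lie in the span
of $A_1^{\leq k_1}\cdot A_1^{\leq k_2}$. Now $\cM_m/\cN_m$ is a polynomial functor
of $\C^N$, and by the Cauchy formula its Schur constituents have at most
$\dim\Sym^2V$ rows. So we may assume $N=r(r+1)/2$. Put
$D=\dim Y=N^2\leq\frac9{16}r^4$.

For $s\times s$ matrices $T_i$, consider the invariant
$\theta=\det(\sum Z_i\otimes T_i)$, of degree $rs$. For each $s\geq r-1$ these
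invariants define the null cone of $G\times G$ \cite[Thm.~1.8]{dm}. A tuple is
in the null cone if and only if there are subspaces $U,U'\subset V^*$ with
$\dim U+\dim U'>r$ and $Z_i(U,U')=0$ for all $i$ \cite{king}. By a dimension
count, $D$ general such invariants $\theta_1,\dots,\theta_D$ already define the
null cone on $Y$. Multiplication by $\theta_i$ preserves $\cN=\bigoplus\cN_j$.

\emph{Step 1: if $j\geq k+Ds$, then $\cM_j=\sum_i\theta_i\cM_{j-s}$.}
Let $\fa=(\theta_1,\dots,\theta_D)\subset\C[Y]$, and let $\ff$ be the ideal
generated by the components of a nonzero $f\in\cM_j$. On a log resolution of
$\fa\ff$, let $\rho$ be the least ratio $\ord_E\ff/\ord_E\fa$ over the divisors
$E$ on which $\fa$ vanishes. Then $\ord\ff\geq\rho\ord\fa$ along every formal arc
in $Y$. Equality holds along some arc $Z(\tau)$ with $0<\ord\fa<\infty$, and we
may assume that this arc is a power series in $\tau^2$.

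Choose $U,U'$ as above for $Z(0)$. By symmetry, $Z_i(0)(U\cap U',U+U')=0$. Take a
basis of $V^*$ whose first $a$ vectors span $U\cap U'$ and whose first $b$
vectors span $U+U'$. Then $c=a+b-r\geq1$. Let $g$ be diagonal, with first $a$
entries $\tau^{-1}$, last $r-b$ entries $\tau$, and all other entries $1$. Then
$Z'=gZg^T$ is again an arc, and $\det g=\tau^{-c}$. We have
$$\theta_i(Z')=(\det g)^{2s}\,\theta_i(Z),\qquad
f(Z')=(\det g)^{2j}\,g\cdot f(Z),$$
and $g$ multiplies the coordinates of $\End(V)^{\otimes k}$ by powers $\tau^e$
with $|e|\leq 2k$. So in passing from $Z$ to $Z'$, $\ord\fa$ drops by $2cs$, while
$\ord\ff$ drops by at least $2cj-2k$. Hence $\rho\geq(j-k)/s\geq D$.

Thus $\ff$ lies in the integral closure of $\fa^D$. Since $\fa$ has $D$
generators, the Brian\c{c}on--Skoda theorem \cite[Ch.~13]{hs} gives
$\ff\subset\fa$. The Reynolds operator completes Step 1.

\emph{Step 2: if $s=r$ and $r$ divides $j$, then
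$(\theta_{i_1}\cdots\theta_{i_{j/r}})^{r^2}\cM_j\subset\cN$ for any indices
$i_1,\dots,i_{j/r}$.}
Let $\theta=\det P$, where $P=\sum Z_i\otimes T_i$. The inverse of $P$ is an
array of tensors $W_{\alpha\beta}\in V_1^*\otimes V_2^*$. These are rational
covariants of $G\times G$ with denominator $\theta$. Antisymmetrizing
$(P^{-1})^{\otimes r^2}$ in its first indices gives $\theta^{-1}$ times the
product of the volume forms of $V_1\otimes\C^r$ and $V_2\otimes\C^r$. Take a
suitable component in the $\C^r$ indices. This expresses
$\theta^{-1}\vol_V^{\otimes 2r}$ as a linear combination of tensor products of
$r^2$ of the $W_{\alpha\beta}$, with indices permuted.

By the First Fundamental Theorem, $f\in\cM_j$ is a combination of contractions of
$rj$ matrices $Z_i$, $2j$ volume forms and some identity tensors. Replace the
volume forms, $2r$ at a time, using $\theta_{i_1},\dots,\theta_{i_{j/r}}$. Then
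$f/(\theta_{i_1}\cdots\theta_{i_{j/r}})$ becomes a combination of contractions of
$Z$'s and $W$'s, with $k$ free upper and $k$ free lower indices. As in the
invariant theory of the orthogonal group \cite{procesi}, each contraction is a
disjoint union of cycles and $k$ paths, along which $Z$'s and $W$'s alternate.

Color the indices along each cycle and path alternately $1$ and $2$, so that each
matrix has one index of each color. Suppose $a$ paths have two upper ends. Then
$a$ paths have two lower ends, and each of these $2a$ paths has one end of each
color. Each of the other $k-2a$ paths has an upper and a lower end of the same
color, and this color is at our disposal. Since $a\leq k_2$, we can arrange that
exactly $k_1$ upper and $k_1$ lower free indices have color $1$.

Whenever a factor has its first index colored $2$, evaluate that factor on the
transposed tuple. This changes nothing on $Y$, and it makes the contraction
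equivariant for $G\times G$. Clearing denominators completes Step 2.

\emph{Conclusion.} Apply Step 1 once, with $r\leq s<2r$ chosen so that $r$ divides
$m'=m-s$. It then suffices to show that $\cM_{m'}=\cN_{m'}$. Let $j$ be the
largest multiple of $r$ less than $k+Dr$. By Step 1 with $s=r$, the space
$\cM_{m'}$ is spanned by products of $\cM_j$ with monomials of degree $(m'-j)/r$
in $\theta_1,\dots,\theta_D$. If this degree is at least $r^2(j/r+D)$, each
monomial is divisible by one of those in Step 2. So it is enough that
$$m\geq(r^2+1)(k+Dr)+r^3D+2r.$$
This holds because $(2r^3+r)D+2r\leq 2r^7$.
\end{proof}

\bpoint{Proof of Theorem~\ref{main}(b)}
Let $m\geq16r^7$ and $d\geq2$. The standard Hermitian form on $V$ induces one on
$A_1^{\otimes d}$. Identify $A_d$ with the tensors that are symmetric in the $d$
factors at each vertex. Multiplication $A_1^{\otimes d}\to A_d$ is then the
orthogonal projection. Suppose $R_1^{\otimes d}\to R_d$ is not surjective, and
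choose $0\neq v\in R_d$ orthogonal to $R_1^{\otimes d}$.

The \emph{support} of $v$ is the set of tuples $(\la^1,\dots,\la^d)$ for which
the corresponding $G^d$-isotypic component of $v$ is nonzero. We will show that
it contains $(0,\dots,0)$, which is a contradiction. Put
$\kappa=\lfloor\frac54r\sqrt n\rfloor$.

\emph{Step 1: the support contains a tuple with all levels at most $\kappa$.}
Let $\{J_a\}$ be a basis of the traceless Hermitian matrices that is orthonormal
for the trace form. The Casimir operator $\sum J_a^2$ acts on $V_\la$ by a scalar
$$c(\la)\geq\sum_b\la_b^2\geq 4\ell(\la)^2/r .$$
Write $J_a^i$ for the action on the $i$th factor of $A_1^{\otimes d}$. If $u$ is
symmetric in the factors $i$ and $j$ at each vertex, then
\begin{equation}\label{variance}
\sum_a\|(J_a^i-J_a^j)u\|^2=\gamma\|u\|^2,\qquad\text{where }\gamma=2(r-1)n .
\end{equation}
To see this, write $(J_a^i-J_a^j)u$ as a sum over the vertices. The term of a
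vertex is antisymmetric there and symmetric elsewhere, so the terms are
orthogonal. On $V$ we have $\sum J_a^2=r-1/r$, and on $\Sym^2V$ we have
$\sum J_a\otimes J_a=1-1/r$. So each vertex contributes $2(r-1)\|u\|^2$.

Since $\sum_iJ_a^iv=0$, summing \eqref{variance} over $i<j$ gives
$\sum_{i,a}\|J_a^iv\|^2=\frac{d-1}2\gamma\|v\|^2$. Choose a tuple in the support
that minimizes $\sum c(\la^i)$, and put $c_i=c(\la^i)$. Then some $c_i$ is at
most $\gamma/2$.

Fix $i\neq j$. Project $v$ to type $\la^h$ in each factor $h\neq i,j$, and to a
type $\nu$ for the diagonal action on the factors $i,j$. Choose $\nu$ so that the
result $u$ has a nonzero component of type $(\la^i,\la^j)$. The triangle
inequality on this component gives $\sqrt{c(\nu)}\leq\sqrt{c_i}+\sqrt{c_j}$. The
support of $u$ lies in that of $v$, and \eqref{variance} applies to $u$. By
minimality and the parallelogram law,
$$2(c_i+c_j)\|u\|^2\leq2\sum_a\left(\|J_a^iu\|^2+\|J_a^ju\|^2\right)
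=(c(\nu)+\gamma)\|u\|^2 .$$
Hence $|\sqrt{c_i}-\sqrt{c_j}|\leq\sqrt\gamma$. It follows that
$\sqrt{c_i}\leq(1+\sqrt2)\sqrt{rn}$ for all $i$, and so $\ell(\la^i)\leq\kappa$.

\emph{Step 2: descent to level zero.}
Among the tuples in the support with all levels $\ell_i\leq\kappa$, choose one
that minimizes $\ell=\sum\ell_i$. Let $v'$ be the corresponding component of $v$.
Proposition~\ref{pair} applies to every $k\leq2\kappa$, since
$$2\kappa(r^2+1)+2r^7\leq\tfrac{25}8r^{7/2}\sqrt m+2r^7
\leq\tfrac{25}{32}m+\tfrac18m<m .$$
Fix $i\neq j$ with $k=\ell_i+\ell_j-1\geq0$. Let $u$ be the projection of $v$ to
type $\la^h$ in each factor $h\neq i,j$, so that
$u\in A_2\otimes A_1^{\otimes(d-2)}$. Suppose $u$ had a nonzero component in
$A_2^{\leq k}\otimes A_1^{\otimes(d-2)}$. By Proposition~\ref{pair}, it would not
be orthogonal to $A_1^{\leq k_1}\otimes A_1^{\leq k_2}\otimes A_1^{\otimes(d-2)}$,
contradicting minimality. So under the diagonal action on the factors $i,j$,
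neither $u$ nor $v'$ has a component of level less than $\ell_i+\ell_j$.

Applying suitable functionals to the multiplicity spaces, we obtain a nonzero
invariant
$$y\in\bigotimes_iV_{\la^i}\subset\bigotimes_i\End(V)^{\otimes\ell_i}
=\End(V)^{\otimes\ell}$$
with the same property. A contraction of an upper with a lower index within
factor $i$ has target of level less than $\ell_i$. A contraction between factors
$i$ and $j$ has target of level less than $\ell_i+\ell_j$. So every contraction
kills $y$. The invariant functionals on $\End(V)^{\otimes\ell}$ are spanned by
the complete contractions, and they cannot all kill $y$. Hence $\ell=0$. \qed

\section{An analysis of an affine chart}\label{chart}

In this section $\vw=1^n$, and we work over $\Z[1/r!]$. Fix a matching $\De$,
whose edges we call \emph{blocks}. The open set $X_\De\neq0$ of $M_{\vw}$ has
coordinate ring $C=R[1/X_\De]_0$, and by \S\ref{edmonds} these open sets cover
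$M_{\vw}$. If $S$ is a set of blocks, with vertex set $Q$, put
$C_S=R(Q)[1/X_S]_0\subset C$.

We will use variables $g_{pq}$ attached to the arcs $p\to q$ of a directed graph,
with multidegree $\ep_q-\ep_p$. Paths, cycles and walks are identified with their
monomials. Paths and cycles have no repeated vertex, and a path may be trivial.
A monomial of multidegree $\sum_{i=1}^j(\ep_{q_i}-\ep_{p_i})$ is a product of
cycles and of $j$ paths leading from the $p_i$ to the $q_i$ in some order.

\num\label{coords}
Fix a block $B_0$. For $b\in B_0$ and $q$ in another block $B$, let $g_{bq}$ be
the coefficient of $x_b$ when $x_q$ is written in the basis $B_0$. Let $g_{qb}$
be the coefficient of $x_q$ when $x_b$ is written in the basis $B$. These are the
arcs of a bipartite directed graph.

\tpoint{Lemma}\label{presentation}
{\em The ring $C$ is generated by the cycles of this directed graph, and
likewise for each $C_S$ with $B_0\in S$. Each cycle lies in such a $C_S$ with
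$|S|\leq r+1$. The ideal of relations among the cycles is generated by relations
that take place in rings $C_S$ with $B_0\in S$ and $|S|\leq2r^2+1$.}

\begin{proof}
Once $[B_0]$ is inverted, the ring generated by all determinants is a polynomial
ring in the $g_{bq}$, with $[B_0]^{\pm1}$ adjoined. Inverting $[B]$ amounts to
adjoining the entries $g_{qb}$ of an inverse matrix. So $C$ is the multidegree
zero part of the polynomial ring on all arcs, modulo the elements
$\sum_{q\in B}g_{bq}g_{qb'}-\delta_{bb'}$. It is therefore generated by cycles,
each of which has at most $r$ vertices outside $B_0$.

There are two kinds of relations. The first are the elements just displayed, each
multiplied by a path from $b'$ to $b$. They involve at most $r+1$ blocks. The
second equate two factorizations of a monomial into cycles. A cycle $c$ of one
factorization has at most $2r$ arcs, so it divides a product of at most $2r$
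cycles of the other. Refactor that product so that $c$ appears, cancel $c$, and
continue. Each such step involves at most $2r^2+1$ blocks.
\end{proof}

\bpoint{The Birkhoff ring}\label{birkhoff}
Let $z=(z_{sp})$ be a square matrix of indeterminates. Let $\cB_d$ be spanned by
the monomials of degree $d$ in every row and every column, and let
$\cB=\bigoplus\cB_d$. By the marriage theorem, $\cB$ is generated by the monomials
$z_\pi=\prod_sz_{s\pi(s)}$, where $\pi$ is a bijection from rows to columns. By
\cite[Thm.~2.1]{yot}, the relations among the $z_\pi$ are generated by binomials
of degrees $2$ and $3$. This is a statement about a monoid, so it holds over any
ring.

Let $\cI$ be the ideal generated by the $(r+1)\times(r+1)$ minors of $z$. Let
$\cJ$ be the ideal generated by the $2\times2$ minors in two fixed columns $p$
and $q$. The next lemma says that these rank conditions can be tested in degree
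one.

\tpoint{Lemma}\label{minors}
{\em Let $\beta:\cB\to\oh$ be a homomorphism to a local ring.
\begin{enumerate}
\item[(a)] Suppose that $z$ is a $k\times k$ array of $r\times r$ matrices, with
$k\geq2(r+1)^2$. Let $u\in\cB_1$ be the product of the determinants of the $k$
diagonal matrices, and suppose that $\beta(u)$ is a unit. If $\beta$ kills
$\cI\cap\cB_1$, then it kills $\cI\cap\cB$.
\item[(b)] Suppose that some $\beta(z_\pi)$ is a unit. If $\beta$ kills
$\cJ\cap\cB_1$, then it kills $\cJ\cap\cB$.
\end{enumerate}}

\begin{proof}
After permuting columns we may assume that $\beta(z_{\mathrm{id}})$ is a unit. In
(a) we choose a monomial of $u$ for this, so that the array is preserved. After
rescaling, $\beta(z_{\mathrm{id}})=1$. Let $g$ be the matrix with diagonal entries
$1$ and with indeterminates $g_{sp}$ elsewhere, and let $P$ be the multigraded
polynomial ring on these arcs. The substitution $z\mapsto g$ identifies
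$\cB/(z_{\mathrm{id}}-1)$ with $P_0$. We compute in the multigraded ring
$\cD=P\otimes_{P_0}\oh$, which has $\cD_0=\oh$. We must show that
$(\cI\cD)_0=0$ in (a), and that $(\cJ\cD)_0=0$ in (b). Since $\oh$ is local, if a
sum of elements of one multidegree is a unit of $\cD$, then so is one of the
terms.

(a) The indices fall into $k$ groups of size $r$. For each group $F$ the
submatrix $g_{FF}$ is invertible over $\cD$. Put
$$E^F_{sp}=g_{sp}-g_{sF}\,g_{FF}^{-1}\,g_{Fp}.$$
This is zero if $s$ or $p$ lies in $F$. Otherwise it is a unit of $\oh$ times the
minor of $g$ with rows $F\cup\{s\}$ and columns $F\cup\{p\}$. The matrix $g-E^F$
factors through $\cD^r$, so its $(r+1)\times(r+1)$ minors vanish. Hence for each
$F$ the entries of $E^F$ generate $\cI\cD$.

The product of the minor just mentioned with a path from $p$ to $s$ avoiding $F$
comes from $\cI\cap\cB_1$: fill the unused rows with diagonal entries. Therefore
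\begin{equation}\label{avoid}
E^F_{sp}\,y=0\quad\text{for every monomial $y$ of multidegree $\ep_s-\ep_p$ that
avoids $F$.}
\end{equation}
Fix a group $F$, and put $\fa_j=(\cI^j\cD)_0$. This ideal of $\oh$ is generated by
the finitely many products
\begin{equation}\label{gens}
\prod_{i=1}^jE^F_{s_ip_i}\,y_i,
\end{equation}
where $y_i$ is a path from $p_i$ to $s_{\sigma(i)}$ and $\sigma$ is a permutation.

\emph{Step 1: every walk is an $\oh$-multiple of a walk with the same ends that
has at most $2r$ vertices outside $F$.}
For $v\notin F$, \eqref{avoid} with $s=p=v$ gives $1=g_{vF}g_{FF}^{-1}g_{Fv}$.
Expanding the right side, we find a cycle in $F\cup\{v\}$ that passes through $v$
and is a unit. Choose a vertex $\bar v\in F$ on it. For $v\in F$ put $\bar v=v$.
If $\bar v=\bar v'$, then there is a walk from $v$ to $v'$ inside
$F\cup\{v,v'\}$ that is a unit. Any other walk from $v$ to $v'$ is an
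$\oh$-multiple of this one.

Given a walk starting at $v$, let $v'$ be its last vertex with $\bar v'=\bar v$.
Make this replacement on the part from $v$ to $v'$, and repeat from the next
vertex. Each element of $F$ serves as $\bar v$ at most once, which proves the
claim.

\emph{Step 2: $\fa_1\neq\oh$.}
Otherwise some $E^F_{sp}$ is a unit. Put $U=F\cup\{s,p\}$. Call $a$ and $b$
equivalent if $\cD$ has a unit of multidegree $\ep_b-\ep_a$. In that case some
path from $a$ to $b$ is a unit. Order the elements of $U$ in each equivalence
class cyclically, and join consecutive ones by unit walks, shortened as in
Step~1. Together these walks have at most $2r(r+2)$ vertices outside $F$. Since
$k\geq2r(r+2)+2$, some group $F'\neq F$ meets none of them.

The minor with rows $F\cup\{s\}$ and columns $F\cup\{p\}$ is a unit for $g$, and
it vanishes for $g-E^{F'}$. So $E^{F'}_{ab}$ is a unit for some $a,b\in U$. Then
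$a$ and $b$ are equivalent, and there is a unit walk from $b$ to $a$ avoiding
$F'$. This contradicts \eqref{avoid}.

\emph{Step 3: $\fa_j=\fa_{j+1}$ for $1\leq j\leq r$.}
Take a generator \eqref{gens}, and replace the $y_i$ by short walks as in Step~1.
It then involves at most $2r^2$ vertices outside $F$, so it avoids some group
$F'$. Consider the minor of $g-E^{F'}$ with rows $F\cup\{s_1\}$ and columns
$F\cup\{p_1\}$. It vanishes, and we expand it to first order in $E^{F'}$. This
shows that, modulo $\cI^2\cD$, the element $E^F_{s_1p_1}$ is an $\oh$-combination
of the $E^{F'}_{ab}$ multiplied by cofactors of $g$ avoiding $F'$. Substitute this
for the first factor of \eqref{gens}. The resulting terms vanish by
\eqref{avoid} for $F'$, and the error lies in $\fa_{j+1}$.

\emph{Step 4: $\fa_{r+1}\subset\fa_1^2$.}
Take a generator \eqref{gens} with $j=r+1$. After multiplication by a homogeneous
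unit, its $i$th factor has multidegree $\ep_{\bar s_{\sigma(i)}}-\ep_{\bar s_i}$.
The $r+1$ arcs $\bar s_i\to\bar s_{\sigma(i)}$ on the $r$ vertices of $F$
decompose into cycles and loops, and there must be at least two of these. The
factors belonging to each one have their product in $\fa_1$.

Thus $\fa_1$ is a finitely generated proper ideal with $\fa_1=\fa_1^2$. By
Nakayama's lemma it is zero.

(b) The principal minor on $p,q$ comes from $\cJ\cap\cB_1$, so $g_{pq}g_{qp}=1$.
Hence $\cJ\cD$ is generated by the minors $\mu_s=g_{sp}-g_{sq}g_{qp}$ with
$s\neq p,q$. Let $y$ be a path from $p$ to $s$. If $y$ avoids $q$, then $\mu_sy$
comes from $\cJ\cap\cB_1$ and vanishes. Otherwise $y$ is an $\oh$-multiple of
$g_{pq}y'$, where $y'$ is a path from $q$ to $s$ avoiding $p$. Then
$\mu_sg_{pq}y'=(g_{sp}g_{pq}-g_{sq})y'$, which also comes from $\cJ\cap\cB_1$.
\end{proof}

\bpoint{Frames}\label{frames}
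We now map the Birkhoff ring to $R$. Let $S=\{B_1,\dots,B_k\}$ be a set of blocks
with vertex set $Q$, and suppose that $m\geq(r+1)k$. Set aside $k$ disjoint
families of $r$ further blocks. A \emph{frame} $F_a$ consists of one vertex from
each block of the $a$th family. For a frame vertex $s$ in a block $B$, let
$h_s(x)$ be the determinant $[B]$ with $x_s$ replaced by $x$. Put
$$\delta=\prod_{a=1}^k\det\bigl(h_s(x_t)\bigr)_{s,t\in F_a}\cdot\prod_B\,[B],$$
where the last product is over the blocks neither in $S$ nor set aside. This is
an invariant of degree one on the complement of $Q$.

By Cramer's rule, $\sum_{s\in B}x_s\otimes h_s$ is $[B]$ times the identity. Also
$\sum_\sigma\sgn(\sigma)\,r^{\#\text{cycles of }\sigma}=r!$, where $\sigma$ runs
over the permutations of $r$ letters. So summing over all choices of the frames
gives
\begin{equation}\label{unity}
\sum_{F_1,\dots,F_k}X_S\,\delta=(r!)^kX_\De .
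\end{equation}

Fix the frames. Index the rows of $z$ by $F_1\cup\dots\cup F_k$ and the columns
by $Q$. For a bijection $\pi$ from rows to columns, form a matching $\Ga_\pi$ from
$\De$ as follows: delete $B_1,\dots,B_k$, replace each frame vertex $s$ by
$\pi(s)$ in its block, and add the edges $F_1,\dots,F_k$. Binomial relations among
the $z_\pi$ give binomial relations of size at most $rk$ among the $X_{\Ga_\pi}$.
In particular there is a homomorphism $\alpha:\cB\to R$ with
$\alpha(z_\pi)=X_{\Ga_\pi}$.

Write $f\in R_d(Q)$ as a combination of graphs. In each graph, assign $d$ of the
$dk$ edges to each frame. If the edge $e$ is assigned to $F_a$, replace $[e]$ by
the minor of $z$ with rows $F_a$ and columns $e$. Call the result
$\tilde f\in\cB_d$. Since
$[F_a]\det(h_s(x_p))_{s\in F_a,\,p\in e}=[e]\det(h_s(x_t))_{s,t\in F_a}$, we have
\begin{equation}\label{lift}
\alpha(\tilde f)=f\,\delta^d .
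\end{equation}
The ideal $\cI$ is the kernel of the substitution $z_{sp}\mapsto y_s(x_p)$, where
the $y_s$ are generic covectors \cite{dp}. This substitution sends $\tilde f$ to
$f\cdot\prod_a\det(y_s:s\in F_a)^d$. Hence $f\mapsto\tilde f$ is a well-defined
ring homomorphism modulo $\cI$.

\tpoint{Proposition}\label{embed}
{\em If $m\geq(r+1)^2$, then $C$ is generated by the ratios $X_\Ga/X_\De$, with
$\Ga$ a matching.}

\begin{proof}
Let $C'$ be the subring they generate. By Lemma~\ref{presentation} it suffices to
show that $c=f/X_S^d$ lies in $C'$ when $|S|=r+1$ and $f\in R_d(Q)$. By
\eqref{lift}, $c\cdot(X_S\delta/X_\De)^d\in C'$ for every choice of frames. By
\eqref{unity}, the elements $(X_S\delta/X_\De)^d$ generate the unit ideal of $C'$.
\end{proof}

Let $\oh$ be a local $\Z[1/r!]$-algebra. An \emph{$L$-solution} is an
$\oh$-point $\xi=[\xi(X_\Ga)]$ of projective space that satisfies the sign and
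Pl\"ucker relations, and the binomial relations of degrees $2$ and $3$ and size at
most $L$. By \S\ref{linear} we may regard it as a linear map $R_1\to\oh$.

\tpoint{Theorem}\label{local}
{\em Let $k\geq2(r+1)^2$ and $m\geq(r+1)k$. Let $\xi$ be an $rk$-solution with
$\xi(X_\De)$ a unit, and let $S$ be a set of $k$ blocks. There is a unique
homomorphism $\phi_S:C_S\to\oh$ such that
$\phi_S(X_\Ga/X_\De)=\xi(X_\Ga)/\xi(X_\De)$ for every matching $\Ga$ containing
all the blocks outside $S$.}

\begin{proof}
Uniqueness follows from Proposition~\ref{embed}, applied to $S$. By
\eqref{unity} we can choose frames with $\xi(X_S\delta)$ a unit. By
\S\ref{birkhoff} there is a homomorphism $\beta:\cB\to\oh$ with
$\beta(z_\pi)=\xi(X_{\Ga_\pi})$. This is the only use of the cubic relations.

On $\cB_1$ we have $\beta=\xi\circ\alpha$. The matrix $(h_s(x_p))$ has rank at
most $r$, so $\beta$ kills $\cI\cap\cB_1$. The element $u=\widetilde{X_S}$, with
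$B_a$ assigned to $F_a$, has $\beta(u)=\xi(X_S\delta)$. So by
Lemma~\ref{minors}(a), $\beta$ kills $\cI\cap\cB$. Therefore
$$\phi_S(f/X_S^d)=\beta(\tilde f)/\beta(u)^d$$
defines a homomorphism. For $d=1$ its value is $\xi(f\delta)/\xi(X_S\delta)$,
which equals $\xi(fX_{\De\setminus S})/\xi(X_\De)$ by \eqref{quad}.
\end{proof}

\section{Proof of the Main Theorem}\label{proofsec}

It remains to prove (a) and (c). We begin with two lemmas about a configuration
$x$ of $n=rm$ vectors over a field. Call a set of vertices \emph{good} if its
vectors can be partitioned into bases. In both lemmas we assume that the set of
all vertices is good.

\tpoint{Lemma (splitting)}\label{split}
{\em There is a constant $K$, depending only on $r$, with the following property.
Over the given field, $R_1$ is spanned by the $X_\Ga$ with
$\Ga=\Ga_1\cdots\Ga_t$, where each $\Ga_i$ has at most $K$ edges and is a matching
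of a good set. In characteristic $0$ one may take $K=r^5$.}

\begin{proof}
Let $\De$ be a partition into bases, and let $\Ga$ be any matching.

In characteristic $0$, the invariants of $SL_r\times SL_r$ on any number of
$r\times r$ matrices are generated in degree at most $r^6$ \cite[Cor.~1.3]{dm}.
Regard $X_\De\otimes X_\Ga$ as such an invariant, as in \S\ref{notideal}. It is
then a sum of products of elements of $R_1(Q_i)\otimes R_1(Q_i)$, where the $Q_i$
partition the vertices and $|Q_i|\leq r^6$. Evaluate the first tensor factor at
$x$. We have $X_\De(x)\neq0$, and a term survives only if all its $Q_i$ are good.

In general we show that if $m$ is large in terms of $r$, then the edges of $\Ga$
can be divided into two nonempty parts with good vertex sets. The lemma follows
by induction. For a subspace $U$ spanned by some of the vectors, and an edge $e$,
put
$$v_e(U)=\dim U-\#\{p\in e:x_p\in U\}.$$
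By \S\ref{edmonds}, a set of edges has good vertex set if and only if the sum of
its $v_e(U)$ is nonnegative for every $U$. Put
$v(U)=\sum_{e\in\Ga}v_e(U)=\sum_{B\in\De}v_B(U)$. Each $v_B(U)$ is nonnegative,
and it vanishes only if $U$ is spanned by a subset of $B$.

Call $U$ \emph{tight} if $v(U)\leq m/2$. A tight subspace is spanned by a subset
of $B$ for at least half of the blocks $B$. So there are at most $2^{r+1}$ tight
subspaces, and the vectors $(v_e(U))_{U\text{ tight}}$ lie in a finite set
depending only on $r$. By Gordan's lemma, $\Ga$ can be divided into packets of at
most $c=c(r)$ edges, each of which has nonnegative sum at every tight $U$.

Assign each packet to one of two parts by a fair coin. If $U$ is not tight, the
sum at $U$ over a given part has mean greater than $m/4$. By Hoeffding's
inequality it is negative with probability at most $\exp(-m/(8r^2c^2))$. There are
at most $(n+1)^r$ subspaces $U$, and a given part is empty with probability at
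most $2^{-m/c}$. So for large $m$ some assignment succeeds.
\end{proof}

The \emph{distance} between two matchings is the number of edges of one that are
not in the other. A version of the next lemma with a larger bound is due to
Laso\'n \cite{lason}. The bound we need comes from the usual matroid partition
algorithm.

\tpoint{Lemma (short steps)}\label{steps}
{\em Any two partitions $\De,\De'$ into bases are joined by a sequence of such
partitions in which consecutive terms are at distance at most $r^2$.}

\begin{proof}
By induction on $m$, it suffices to bring one block $B$ of $\De'$ into $\De$ in
one step. Discard a block of $\De$ that meets $B$, and delete the elements of $B$
from the others. This leaves $m-1$ independent sets, and at most $r-1$ uncovered
elements outside $B$. We show that an uncovered element $p$ can be inserted by
changing at most $r$ of the sets. In all, at most $r+(r-1)r$ blocks then change.

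Draw an arc $q\to q'$ if $q'$ lies in the circuit that $q$ forms with one of the
sets not containing $q$. Call $q$ \emph{free} if it can be added to one of the
sets not containing it. Exchanging along a shortest path from $p$ to a free
element inserts $p$ and keeps the sets independent \cite[\S 42.3]{schrijver}.

Let $L_i$ consist of the elements reachable from $p$ in at most $i$ steps. If
$L_i$ has no free element, then for each of the $m-1$ sets, the span of its
intersection with $L_{i+1}$ contains $L_i$. If moreover $L_{i+1}$ and $L_i$ had
the same span $U$, then $U$ would contain more than $(m-1)\dim U$ vectors outside
$B$. This is impossible, as the complement of $B$ is good. So the spans grow
until a free element appears, and one appears in $L_{r-1}$.
\end{proof}

Take $K$ from Lemma~\ref{split}, put $k=\max(K+1,\,2(r+1)^2)$, and assume that
$m\geq(r+1)k$. In characteristic $0$ we have $k=r^5+1$ and $(r+1)k\leq2r^6$. For
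part (c) we take $m_0(r)=(r+1)k$.

By Proposition~\ref{embed} and the surjection \eqref{clump}, the $X_\Ga$ embed
$M_{\vw}$. The image satisfies our relations. Closed subschemes are determined by
their points with values in local rings, so (a) and (c) follow from the next
claim.

\tpoint{Claim}\label{claim}
{\em Let $\oh$ be a local $\Q$-algebra in case \textup{(a)}, and a local
$\Z[1/r!]$-algebra in case \textup{(c)}. Every $rk$-solution
$\xi:R_{\vw,1}\to\oh$ extends to a ring homomorphism $R_{\vw}\to\oh$.}

\medskip
We treat the equilateral case first.

\epoint{Gluing}
Choose $\De$ with $\xi(X_\De)$ a unit. Theorem~\ref{local} gives a map $\phi_S$
for every set $S$ of $k$ blocks. If two such sets $S,S'$ share $k-1$ blocks, then
$\phi_S$ and $\phi_{S'}$ agree on $C_{S\cap S'}$, by Proposition~\ref{embed}.
Changing one block at a time, we see that they agree on $C_{S\cap S'}$ in all
cases. Since $k\geq2r^2+1$, Lemma~\ref{presentation} gives a homomorphism
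$\phi:C\to\oh$ that extends every $\phi_S$ with $B_0\in S$. Define
$$\eta_\De:R\to\oh,\qquad\eta_\De(f)=\xi(X_\De)^d\,\phi(f/X_\De^d)
\quad\text{for }f\in R_d .$$
This homomorphism agrees with $\xi$ on all matchings within distance $k-1$ of
$\De$.

\epoint{Overlap argument}\label{overlap}
Suppose that $\De'$ is within distance $r^2$ of $\De$, and that
$\eta_\De(X_{\De'})$ is a unit. This unit is $\xi(X_{\De'})$, so $\eta_{\De'}$ is
defined. Since $r^2+(r+1)^2\leq k-1$, both $\eta_\De$ and $\eta_{\De'}$ agree with
$\xi$ on the matchings $\Ga$ within distance $(r+1)^2$ of $\De'$. The
corresponding ratios $X_\Ga/X_{\De'}$ generate the ring of the chart of $\De'$.
This follows from Lemma~\ref{presentation}, and from Proposition~\ref{embed}
applied to sets of $(r+1)^2$ blocks. Hence $\eta_\De=\eta_{\De'}$.

Write $\eta=\eta_\De$. Choose a configuration $x$, over an extension of the
residue field of $\oh$, that represents the reduction of $\eta$. Then
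$\eta(X_{\De'})$ is a unit exactly when $\De'$ partitions $x$ into bases. By
Lemma~\ref{steps} and the previous paragraph, $\eta=\eta_{\De'}$ for every such
$\De'$. So $\eta$ and $\xi$ agree on all matchings within distance $k-1$ of any
partition of $x$ into bases.

\epoint{The remaining coordinates}
By Lemma~\ref{split} and Nakayama's lemma, it suffices to show that
$\xi(X_\Ga)=\eta(X_\Ga)$ when $\Ga=\Ga_1\cdots\Ga_t$ is as in that lemma. Let
$\De_i$ partition the vertices of $\Ga_i$ into bases, and put
$\De'=\De_1\cdots\De_t$. Let $\Ga^{(i)}$ be $\De'$ with $\De_i$ replaced by
$\Ga_i$. Repeated use of relations \eqref{quad} of size at most $K$ gives
$$X_\Ga\,X_{\De'}^{\,t-1}=X_{\Ga^{(1)}}\cdots X_{\Ga^{(t)}},$$
so both $\xi$ and $\eta$ satisfy this equation. By \S\ref{overlap} they agree on
each $X_{\Ga^{(i)}}$, and they take the same unit value on $X_{\De'}$. Hence they
agree on $X_\Ga$. This proves Claim~\ref{claim} in the equilateral case.

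\bpoint{General weights}
Let $R=R_{1^{|\vw|}}$. An $rk$-solution for $\vw$ pulls back along \eqref{clump}
to an $rk$-solution for $1^{|\vw|}$, which extends to $\eta:R\to\oh$. We know that
$\eta$ kills the kernel of \eqref{clump} in degree one, and must show that it does
so in all degrees. Choose $\De$ with $\eta(X_\De)$ a unit, and let
$\phi:C\to\oh$ be the induced map. Then $X_\De$ is not in the kernel, so the
vertices of a clump lie in distinct blocks.

Let $f_0\in R_{d_0}$ be in the kernel. As a polynomial, it lies in the ideal
generated by the $2\times2$ minors of the pairs $(x_p,x_q)$, with $p$ and $q$ in
one clump. Write all vectors in the basis $B_0$, as in \S\ref{coords}. Then
$f_0/X_\De^{d_0}$ is a $C$-linear combination of elements $c$, each of which is
such a minor times two paths, from $p$ and from $q$ to $B_0$. Each path has at
most $r$ vertices outside $B_0$. So $c=f/X_S^d$, where $|S|=2r+1$, and
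$f\in R_d(Q)$ vanishes when $x_p=x_q$. It suffices to show that $\phi(c)=0$.

Order the vertices so that $p$ and $q$ come first. The standard monomials with no
edge containing both $p$ and $q$ remain distinct standard monomials when $p$ and
$q$ are identified. Hence $f$ is a combination of graphs that have an edge
containing both. In the construction of \S\ref{frames} we may therefore take
$\tilde f\in\cJ$.

By \eqref{unity}, choose frames with $\eta(X_S\delta)$ a unit, and put
$\beta=\eta\circ\alpha$. Then $\beta(\cB_1)$ contains a unit. The elements of
$\alpha(\cJ\cap\cB_1)$ vanish when $x_p=x_q$, so $\beta$ kills $\cJ\cap\cB_1$. By
Lemma~\ref{minors}(b) and \eqref{lift},
$$\phi(c)\,\eta(X_S\delta)^d=\eta(f\delta^d)=\beta(\tilde f)=0 .$$
Thus $\phi(c)=0$. This proves Claim~\ref{claim}, and with it the Main
Theorem~\ref{main}. \qed

\end{document}
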